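# Symplectic tori without unobstructed Lagrangians

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that every closed Lagrangian submanifold of a very general symplectic torus of dimension at least four bounds a holomorphic disc, for every tame almost complex structure, and we find the exact degree of irrationality which forces this. In an arbitrary linear symplectic torus of dimension $2n$, a Lagrangian which bounds no discs has second Betti number at least $\binom n2$. We also give tori in which non-zero homology classes are represented by graded immersed Lagrangians, but which contain no unobstructed Lagrangian. This is a symplectic counterpart of Voisin's counterexample to the Kähler Hodge conjecture. The proofs approximate the symplectic form by rational ones, and use Bridgeland stability on the mirror to extract a homology class of bounded size.

## 1. Introduction

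### 1.1 Non-existence theorems

Gromov proved that every closed Lagrangian in $\mathbb C^n$ bounds a non-constant holomorphic disc [Gr85]. In a closed aspherical symplectic manifold this often fails, and the Lagrangians for which it fails are the basic objects of the Fukaya category. We call a non-empty closed embedded Lagrangian $L\subset (X,\omega)$ *unobstructed* if it bounds no non-constant $J$-holomorphic disc for some $\omega$-tame $J$. This condition is also known as tautological unobstructedness. We do not require $L$ to be graded, oriented or spin.

Sheridan and Smith [SS21] showed that irrationality of the symplectic form can rule out unobstructed Lagrangian *cobordisms* between the fibres of a torus fibration, even when immersed cobordisms exist. Their argument uses tropical curves in the base, so it needs a fibration, and then the fibres themselves are unobstructed. We show that sufficient irrationality rules out unobstructed Lagrangians altogether.

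A *linear symplectic torus* is a quotient $X=V/\Gamma$ of a $2n$-dimensional symplectic vector space $(V,\omega)$ by a lattice. Let $d(\omega)$ be the dimension of the $\mathbb Q$-vector space spanned by the periods of $\omega$. A very general form has $d(\omega)=n(2n-1)$.

**Theorem 1.1** (= Corollary 5.6). *Suppose $d(\omega)>n(3n-1)/2$, as holds for very general $\omega$ when $n\ge2$. Then every closed Lagrangian in $X$ bounds a non-constant $J$-holomorphic disc, for every $\omega$-tame $J$. The threshold is sharp.*

For these tori the Fukaya category and the unobstructed cobordism groups considered in [SS21] therefore vanish. We know of no earlier closed symplectically aspherical manifold in which Gromov's theorem was proved for all Lagrangians.

Theorem 1.1 follows from a topological restriction which holds in every linear torus, including the standard one.

**Theorem 1.2** (= Corollary 5.5). *If $L\subset X$ is unobstructed, then $H^2(X;\mathbb R)\to H^2(L;\mathbb R)$ has rank at least $\binom n2$. If equality holds and $n\ge3$, then $X$ is fibred by linear Lagrangian tori, and restriction to a fibre has the same kernel.*

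Linear Lagrangian tori attain equality. The theorem is elementary when $L$ is oriented and homologically non-trivial; its content is that no such hypothesis is needed.

A class $\alpha\in H_n(X;\mathbb R)$ is *primitive* if $[\omega]\cap\alpha=0$. The class of an oriented Lagrangian is primitive. The tori of Theorem 1.1 have no non-zero rational primitive class, but unobstructed Lagrangians can be absent even when such classes exist.

**Theorem 1.3** (= Corollary 5.7). *For each $n\ge2$ there is a linear symplectic torus of dimension $2n$ with the following properties.*

1. *The integral primitive classes form a lattice of rank two.*
2. *Each of them has a non-zero multiple represented by a graded immersed Lagrangian and, if $n$ is odd, by an oriented embedded Lagrangian.*
3. *There is no unobstructed Lagrangian.*

**Remark 1.4.** One may instead allow discs and cancel them by bounding cochains. In Section 6 we show that the Fukaya categories of the tori in Theorems 1.1 and 1.3 vanish in that sense too, *conditionally* on two properties of that theory (Assumption 6.1). The theorems of this introduction do not use the assumption.

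### 1.2 Unobstructed Lagrangians and primitive classes

A *flat structure* on $X$ is a constant $\omega$-compatible complex structure $I$. It determines a flat metric, a norm on $H_n(X;\mathbb R)=\wedge^nV$, and a form $\Omega_I=dz_1\wedge\dots\wedge dz_n$ in unitary coordinates, unique up to phase. For a Lagrangian $L$, put
$$R_L=\ker\big(H^2(X;\mathbb R)\to H^2(L;\mathbb R)\big).$$
This is a rational subspace containing $[\omega]$. The results above all come from the following one.

**Theorem 1.5** (= Theorem 5.3). *There is a constant $C_n$, depending only on $n$, with the following property. If $L\subset X$ is unobstructed and $I$ is a flat structure, there is a non-zero $\alpha\in H_n(X;\mathbb Z)$ such that*
$$\eta\cap\alpha=0\ \text{ for all }\eta\in R_L,\qquad \|\alpha\|\le C_n\,|\Omega_I(\alpha)|.$$

The class $\alpha$ need not be $[L]$, which may be zero or undefined.

Naively one would take $\alpha$ to be the class of a special Lagrangian piece of $L$, as in Joyce's version of the Thomas–Yau conjecture [Jo15]. We neither construct such pieces nor define a stability condition on the Fukaya category of $X$. Instead we deform $\omega$ inside $R_L$ to a nearby rational form, which keeps $L$ unobstructed. The deformed torus is mirror to an abelian variety $Y$, and $L$ defines a non-zero periodic complex on $Y$. We take $\alpha$ from a Harder–Narasimhan factor of a long truncation of that complex.

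The difficulty is uniformity. Rational tori contain many unobstructed Lagrangians, and $Y$ changes with the approximation. The main estimate, Proposition 5.1, bounds $\|\alpha\|$ by the volume of $L$ with a constant independent of $Y$. To prove it we use isogenies to transport the problem to one fixed abelian variety, and we bound Floer groups by averaging over translates of linear tori. Only finitely many classes can then occur, and one of them survives in the limit.

### 1.3 Obstructions and the Hodge conjecture

Primitive classes are mirror to Hodge classes. Representing them by unobstructed Lagrangians is thus mirror to representing Hodge classes by complexes of coherent sheaves; see [LS26] for a recent discussion of this approach to the Hodge conjecture. Voisin [Vo02] found non-algebraic complex tori whose Weil classes are not generated by Chern classes of coherent sheaves. Theorem 1.3 uses classes of the same kind. It shows that an existence theorem for unobstructed Lagrangians needs some positivity beyond the hypotheses of the $h$-principle.

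The closest earlier results concern Lagrangians of prescribed topology. Abouzaid and Smith [AS10] used mirror symmetry to constrain Maslov zero surfaces in $T^4$. Sheridan and Smith [SS20] and Entov and Verbitsky [EV23] constrained Maslov zero Lagrangian tori in K3 surfaces and in tori. The idea of deforming the symplectic form while keeping the Lagrangian appears in those two papers, and keeping $J$ fixed during a deformation is Fukaya's trick [Fu10]. Our use of the diagonal follows [AS10]. Stability conditions on Fukaya categories of tori were studied conjecturally by Haiden [Ha18].

On the algebraic side we rely on Liu's stability conditions [Liu21], as refined in the preprints [LMPSZ25, LLL+26]. Transporting stability conditions by isogenies is a method of [BMS16], also used in [Li26]. Enlarging the support property by symmetries is an idea from [OPT22], and general results on full support are in [Ch26, GRRZ26]. Bounding mass by morphisms from a generator goes back to [DHKK14, Ik21].

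## 2. Mirror preliminaries

Let $\Bbbk$ be $\overline{\mathbb F}_2$ or $\mathbb C$, and let $\Lambda$ be the Novikov field over $\Bbbk$, with variable $q$. All varieties and Floer groups are taken over an algebraic closure of $\Lambda$. Sections 2 and 3 apply to both choices of $\Bbbk$. Sections 4 and 5 use $\overline{\mathbb F}_2$, and Section 6 uses $\mathbb C$.

### 2.1 Integral tori

Suppose $[\omega]$ is integral. There are linear coordinates $(x,\theta)\in\mathbb R^n\times\mathbb R^n$ in which
$$\omega=\sum dx_j\wedge d\theta_j,\qquad \Gamma=D\mathbb Z^n\oplus\mathbb Z^n,\qquad D=\operatorname{diag}(d_1,\dots,d_n),$$
for positive integers $d_j$. The Pfaffian of $\omega$ on $\Gamma$ is $\pm\det D$, and $X$ has volume $\det D$ for every flat structure.

The torus $X$ fibres over $B=\mathbb R^n/D\mathbb Z^n$ with a Lagrangian section. Its mirror is the product of Tate curves
$$Y=\prod_j\mathbb G_m/q^{d_j\mathbb Z},$$
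which we regard as an abelian variety. Put $E=\mathbb G_m/q^{\mathbb Z}$ and $A=E^n$. The identity of $\mathbb G_m^n$ induces an isogeny $\phi:Y\to A$ of degree $\det D$. Note that $A$ does not depend on $X$.

For a symmetric matrix $S$, write
$$\pi_S=(e_1,Se_1)\wedge\dots\wedge(e_n,Se_n)\in\wedge^nV.$$
This class is primitive, since the graph of $S$ is Lagrangian.

### 2.2 Chern characters

Consider the exterior algebra over $\mathbb Q$ on generators $a_1,\dots,a_n,b_1,\dots,b_n$. Identify a rational symmetric matrix $S$ with $\sum S_{ij}a_ib_j$. These elements generate a subalgebra $\mathcal N$, which is spanned by the exponentials $e^S$. Normalize the top-degree functional by $\int e^S=\det S$.

Let $\ell$ be a prime different from the characteristic. The Tate module of $\mathbb G_m/q^{d\mathbb Z}$ has a basis consisting of a compatible system of roots of unity and the system $(q^{d/\ell^k})_k$. The dual bases identify $H^*(A;\mathbb Z_\ell)$ with the exterior algebra on the $a_i$ and $b_j$, and $NS(A)$ with the integral symmetric matrices.

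We identify the rational cohomology of $Y$ with that of $A$ by $\phi^*$. Then $H^*(Y;\mathbb Z_\ell)$ is the exterior algebra on the $a_i$ and $b_j/d_j$, and $\int_Y=\det(D)\int$.

Let $\delta$ be the largest power of $2$ dividing $\det D$ in characteristic $2$, and let $\delta=1$ in characteristic $0$.

**Lemma 2.1.**

1. *The pairing $\int\xi\xi'$ on $\mathcal N$ is non-degenerate, and $\operatorname{ch}(F)\in\mathcal N$ for all $F\in D^b(Y)$.*
2. *There is an injective linear map $\mathcal N\to\wedge^nV$ sending $e^S$ to $\det(D)\pi_S$. The image $[F]_Y$ of $\operatorname{ch}(F)$ is primitive.*
3. *There is a positive integer $N_0$, independent of $D$ and $F$, such that $N_0\delta[F]_Y\in H_n(X;\mathbb Z)$.*

*Proof.* (1) Since $j(E)$ is transcendental over $\Bbbk$, the geometric monodromy of $E$ is open in $SL_2(\mathbb Z_\ell)$ [Ig59]. Cycle classes are fixed by an open subgroup, so they are $SL_2$-invariant. By the first fundamental theorem of invariant theory, the invariant subalgebra is $\mathcal N\otimes\mathbb Q_\ell$, and the Poincaré pairing is perfect on it. The pairings of $\operatorname{ch}(F)$ with products of divisors are rational and independent of $\ell$. Hence $\operatorname{ch}(F)$ is an element of $\mathcal N$ independent of $\ell$.

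(2) The coefficients of $e^S$ in the monomials in $a_i$ and $b_j/d_j$ are the minors of $SD$, up to signs independent of $S$. The same is true of the coefficients of
$$\det(D)\pi_S=\bigwedge_j(d_je_j,SDe_j)$$
in the standard basis of $\wedge^n\Gamma$. So the map is well-defined and injective, and it preserves $\ell$-integrality. Its image is spanned by primitive classes.

(3) The class $n!\operatorname{ch}(F)$ is an integral polynomial in the rank and Chern classes. Thus $n![F]_Y$ is integral at every prime other than the characteristic.

It remains to treat the prime $2$ in characteristic $2$. We have $[F]_Y=[\phi_*F]_A$. By (1) and Riemann–Roch, the classes of objects of $D^b(A)$ lie in a fixed lattice. Finally, $\det(D)\wedge^n\mathbb Z^{2n}\subset\wedge^n\Gamma$. ∎

### 2.3 Linear Lagrangians

For a rational symmetric matrix $S$, let $P_S\subset X$ be the image of $\{\theta=Sx\}$. A translate $P$ of $P_S$ is a *linear torus of slope $S$*. If it covers $B$ with degree $r$, then for any flat structure
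$$\operatorname{vol}(P)=r\det(D)\,\|\pi_S\|.\tag{2.1}$$
It is a section exactly when $SD$ is integral. Every linear Lagrangian torus $P$, whether or not it is transverse to the fibres, admits a brane structure and has $\pi_2(X,P)=0$.

We use mirror symmetry only for these Lagrangians.

**Theorem 2.2** (Abouzaid [Ab17], [Ab21, Corollary 1.2]). *The family Floer functor embeds the Fukaya category of any finite collection of linear Lagrangian branes fully faithfully in a dg enhancement of $D^b(Y)$. The image $W_P$ of a brane $P$ does not depend on the collection.*

Here we have used rigid analytic GAGA, and have dualized if necessary to make the functor covariant. If $P$ has slope $S$, its $r$ intersection points with each fibre have the same degree. We choose the grading so that $W_P$ is a vector bundle of rank $r$.

For a section, $W_P$ is the line bundle with factor of automorphy $q^{\gamma^tS\gamma/2}z^{S\gamma}$, up to $\operatorname{Pic}^0(Y)$; see [KS01, Fu02]. We fix sign conventions so that its first Chern class is $S$.

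Recall that a vector bundle is *semi-homogeneous* if each of its translates is a twist of it by an element of $\operatorname{Pic}^0$. We need the following facts, which hold in any characteristic [Mu78, §§5–7].

- A simple bundle $W$ is semi-homogeneous if and only if $\dim\operatorname{Ext}^1(W,W)=n$.
- The direct image of a line bundle under an isogeny is semi-homogeneous.
- A semi-homogeneous bundle has Chern character $re^\mu$, where $r$ is its rank and $\mu=c_1/r$ is its slope.
- Such a bundle is an iterated extension of simple semi-homogeneous bundles of slope $\mu$, and any two of these differ by an element of $\operatorname{Pic}^0$.

**Lemma 2.3.** *If $P$ has slope $S$, then $W_P$ is simple and semi-homogeneous of slope $S$.*

*Proof.* We have $\operatorname{Ext}^*(W_P,W_P)\cong H^*(T^n)$, so $W_P$ is simple and semi-homogeneous, of some slope $\mu$.

Let $P_{S'}$ be a section with $\det(S-S')\neq0$. It meets $P$ in $r\det(D)|\det(S-S')|$ points, all of the same degree. Riemann–Roch gives $|\det(\mu-S')|=|\det(S-S')|$. Such $S'$ are Zariski dense, so the two determinants agree up to sign as polynomials in $S'$. Comparing the terms of degrees $n$ and $n-1$ gives $\mu=S$. ∎

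**Lemma 2.4.** *Finitely many of the line bundles mirror to the sections $P_{k\cdot\mathrm{Id}}$, $k\in\mathbb Z$, split-generate $D^b(Y)$.*

*Proof.* Numerically these are the powers of an ample class. By Fujita vanishing and Castelnuovo–Mumford regularity, any coherent sheaf is a quotient of a sum of copies of the $k$th one for $k\ll0$. So it has a left resolution by such sums. As $Y$ is smooth, the sheaf is a direct summand of a finite part of the resolution. Apply this to the cohomology sheaves of a split-generator. ∎

If a vector bundle $G$ split-generates $D^b(Y)$, then $G^\vee\boxtimes G$ split-generates $D^b(Y\times Y)$ [BV03]. Applying this to the diagonal, we find an integer $c$ with the following property.

> (∗) Every $F\in D_{qc}(Y)$ is a direct summand of an iterated cone of $c$ shifts of $R\operatorname{Hom}(G,F)\otimes G$.

## 3. Stability conditions

### 3.1 Products of elliptic curves

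A stability condition [Br07] consists of a central charge $Z$ and categories of semistable objects of each real phase. Non-zero semistable objects have non-zero central charge. Every object $F$ has finitely many Harder–Narasimhan (HN) factors $F_i$, and its *mass* is $\sum|Z(F_i)|$. Mass is invariant under shifts, additive on direct sums, and subadditive in exact triangles [Ik21, Proposition 3.3].

Let $H_j=a_jb_j$ and $H=\sum H_j$. For $F\in D^b(A)$ put
$$Z(F)=-\int e^{-iH}\operatorname{ch}(F)\in\mathbb Z[i].$$
Let $I_0$ be the flat structure with complex coordinates $x_j+i\theta_j$, and let $\Omega_0$ be its volume form. Evaluating on $e^S$ shows that
$$Z(F)=-(-i)^n\,\Omega_0([F]_A).\tag{3.1}$$

**Theorem 3.1** (Liu; Li–Macrì–Perry–Stellari–Zhao).

1. *There is a stability condition $\sigma$ on $D^b(A)$ with central charge $Z$, for which all skyscraper sheaves are stable of phase $1$. There is a constant $C$ such that*
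$$\Big|\int H_{j_1}\cdots H_{j_s}\operatorname{ch}(F)\Big|\le C|Z(F)|$$
*for all semistable $F$, all $s\geq 0$ and all $j_1<\dots<j_s$.*
2. *It is the only stability condition with central charge $Z$ for which skyscraper sheaves have phase $1$.*

Part (1) is [Liu21, Theorem 5.9] together with [LMPSZ25, Theorem 4.5] and [FLZ22]; see [LLL+26, §4] for arbitrary base fields. Part (2) is [LMPSZ25, Theorem 1.1], applied with the lattice $\mathbb Z[i]$, for which the support property is automatic.

We call a stability condition on an abelian variety *homogeneous* if it is preserved by translations and by $\operatorname{Pic}^0$. Part (2) shows that $\sigma$ is homogeneous.

### 3.2 Isogenies

**Lemma 3.2.** *Let $\Psi$ be pushforward or pullback by an isogeny, or tensor product with a line bundle. Suppose its target carries a homogeneous stability condition with discrete central charge. Declaring $F$ semistable of a given phase when $\Psi F$ is so defines a homogeneous stability condition on the source, and $\Psi$ preserves HN filtrations.*

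*Proof.* The case of a line bundle is clear, since translation changes a line bundle by an element of $\operatorname{Pic}^0$.

For an isogeny $u$, the bundle $u_*\mathcal O$ is an iterated extension of elements of $\operatorname{Pic}^0$. Tensoring with it therefore preserves the semistable objects of each phase. By Polishchuk's theorem [Po07, Corollary 2.2.2], this implies that $u_*$ induces a stability condition as stated. It is homogeneous by the projection formula, because $u$ is surjective on points and $u^*$ is surjective on $\operatorname{Pic}^0$.

The Fourier–Mukai transform exchanges translations with $\operatorname{Pic}^0$, and pullback by an isogeny with pushforward by its dual [Mu81]. This reduces pullbacks to the previous case. ∎

Let $U\in GL_n(\mathbb Q)$ have positive determinant, and let $T$ be a rational symmetric matrix. Define a linear symplectomorphism of $V$ by
$$g(x,\theta)=\big(Ux,\ U^{-t}(\theta+Tx)\big).$$
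The corresponding real group acts transitively on flat structures. Hence the structures $g^*I_0$ are dense.

Choose a positive integer $m$, divisible by every $d_j$, such that $mU$ and $m^2T$ are integral. We use three pieces of data:

- the isogeny $f:A\to Y$ induced by $z\mapsto z^m$, of degree $m^{2n}/\det D$;
- a line bundle $M$ on $A$ of class $m^2T$;
- the isogeny $u:A\to A$ with matrix $mU$.

Define
$$\Phi:D^b(Y)\to D^b(A),\qquad \Phi F=u_*(M\otimes f^*F),\qquad \kappa=\frac{m^{2n}\det U}{\det D}.$$
This functor is exact and faithful on coherent sheaves. Its left adjoint is $F'\mapsto f_*(M^{-1}\otimes u^*F')$, since the canonical bundles are trivial.

**Lemma 3.3.** *We have $[\Phi F]_A=\kappa\,g[F]_Y$. The HN factors of $\Phi F$ with respect to $\sigma$ have the form $\Phi F_i$, with $F_i\in D^b(Y)$.*

*Proof.* Put $S'=U^{-t}(S+T)U^{-1}$. On Chern characters, $\Phi$ sends $e^S$ to $\det(mU)^2e^{S'}$. Also $g\pi_S=\det(U)\pi_{S'}$. This proves the formula. For the second statement, apply Lemma 3.2 three times. ∎

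### 3.3 Support and mass

In this subsection norms are taken with respect to $I_0$.

**Lemma 3.4.** *There is a constant $C_0$ such that $\|[F]_A\|\le C_0|Z(F)|$ for all $\sigma$-semistable $F$.*

*Proof.* Take $Y=A$, $T=0$ and $U\in SO(n,\mathbb Q)$. Then $g$ preserves $\Omega_0$, so $Z\circ\Phi=\kappa Z$. The functor $\Phi$ takes skyscrapers to sheaves of finite length, which are semistable of phase $1$. By Theorem 3.1(2), the stability condition induced by $\Phi$ has the same semistable objects as $\sigma$. Thus $\Phi F$ is semistable whenever $F$ is.

For $v\in\mathbb R^n$ write $h_v=vv^t=(\sum v_ia_i)(\sum v_jb_j)$. Applying Theorem 3.1(1) to $\Phi F$ gives
$$\Big|\int h_{v_1}\cdots h_{v_s}\operatorname{ch}(F)\Big|\le C|Z(F)|$$
whenever $v_1,\dots,v_s$ are distinct rows of $U$.

The products $h_{v_1}\cdots h_{v_s}$ with arbitrary $v_i$ span $\mathcal N\otimes\mathbb R$. Such a product depends only on $v_1\wedge\dots\wedge v_s$, and does so quadratically. Hence orthonormal tuples already span. As $SO(n,\mathbb Q)$ is dense in $SO(n)$, the rows of finitely many $U$ suffice. The lemma now follows from non-degeneracy of the pairing on $\mathcal N$. ∎

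For $0\le k\le n$, let $G_k$ be the $k$th power of a fixed very ample line bundle of class $3H$ on $A$.

**Lemma 3.5.**

1. *There is a constant $C_1$ such that, for all $F\in D^b(A)$ and $\xi\in\operatorname{Pic}^0(A)$,*
$$\operatorname{mass}(F)\le C_1\sum_{k=0}^n\dim\operatorname{Hom}^*(G_k\otimes\xi,F).$$
2. *The cohomology sheaves of a $\sigma$-semistable object lie in $n+1$ consecutive degrees.*

*Proof.* (1) The bundle $\bigoplus G_k$ split-generates [Or09]. For trivial $\xi$, use (∗) and subadditivity of mass. The general case follows by homogeneity.

(2) Suppose $F$ has phase in $(0,1]$. Comparing phases gives $\operatorname{Hom}(F,\mathcal O_y[j])=0$ for $j<0$. By Serre duality the same holds for $j>n$. So the minimal free resolution of $F$ at every point $y$ lies in degrees $[-n,0]$. ∎

The constants $C_0$ and $C_1$ depend only on $n$ and our fixed field.

## 4. From Lagrangians to sheaves

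In this section $[\omega]$ is integral, $\Bbbk=\overline{\mathbb F}_2$, and $L$ bounds no $J$-holomorphic discs.

### 4.1 Floer modules

Let $\mathcal A$ be the Fukaya category of a finite collection of linear Lagrangian branes. Extend its perturbation data to polygons with one boundary component on $L$, using tame almost complex structures which equal $J$ along that component; compare [Se08, Se14].

There are no sphere bubbles, since $\pi_2(X)=0$. There are no disc bubbles on linear tori, since $\pi_2(X,P)=0$, and none on $L$, by hypothesis. Counting polygons modulo $2$, weighted by area, therefore makes $P\mapsto CF(P,L)$ an ungraded cohomologically unital $\mathcal A$-module.

Place a copy of $CF(P,L)$ in every degree. This gives a graded module $\mathcal M_L$ with
$$H^i\mathcal M_L(P)=HF(P,L)\quad\text{for all }i,\qquad \mathcal M_L\cong\mathcal M_L[1].$$

**Lemma 4.1.** *We have $HF(P_{k\cdot\mathrm{Id}},L)\ne0$ for some $k\in\mathbb Z$.*

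*Proof.* Let $\overline X$ be $X$ with the opposite symplectic form. The Lagrangian $L\times L\subset X\times\overline X$ bounds no discs for $J\oplus-J$. It therefore defines a module over any finite collection of linear branes in this product.

Reversing $\theta$ identifies $\overline X$ with $X$. By Theorem 2.2 and Lemma 2.4 for the product, the diagonal $\Delta$ is split-generated by finitely many of the branes $P_{k\cdot\mathrm{Id}}\times P_{-k\cdot\mathrm{Id}}$.

If the lemma failed, the Künneth formula would show that the module of $L\times L$ is acyclic on these branes, and hence on $\Delta$. But unfolding strips gives $HF(\Delta,L\times L)\cong HF(L,L)$. In the absence of $J$-holomorphic discs, the PSS map identifies this group with the cohomology of $L$, which is non-zero. ∎

### 4.2 A periodic complex

**Proposition 4.2.** *Let $P_0,\dots,P_n$ be linear tori transverse to the fibres and to $L$. There is a non-zero $\mathcal L\in D_{qc}(Y)$, with coherent cohomology sheaves, such that $\mathcal L\cong\mathcal L[2]$ and*
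$$\dim\operatorname{Hom}(W_{P_k},\mathcal L[i])\le\#(P_k\cap L)\qquad\text{for all }i,k.$$

*Proof.* Let $\mathcal A$ consist of the $P_k$, a split-generating collection of sections from Lemma 2.4, and the section from Lemma 4.1. The bundles mirror to these branes are compact generators of $D_{qc}(Y)$. Hence the derived category of $\mathcal A$-modules is equivalent to $D_{qc}(Y)$ [BV03].

Let $\mathcal L$ correspond to $\mathcal M_L$. It is periodic, and $\operatorname{Hom}(W_P,\mathcal L[i])=HF(P,L)$ for each $P$ in the collection. This gives the inequality, and shows that $\mathcal L\ne0$. These groups are finite-dimensional in each degree, so (∗) shows that the cohomology sheaves are coherent. ∎

Let $\mathcal L_N=\tau_{\ge0}\tau_{\le N}\mathcal L\in D^b(Y)$.

**Lemma 4.3.** *The complex $\mathcal L_N$ has at least $N/2$ non-zero cohomology sheaves, and as $N\to\infty$,*
$$\dim\operatorname{Hom}^*(W_{P_k},\mathcal L_N)\le N\cdot\#(P_k\cap L)+O(1).$$

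*Proof.* The first statement follows from periodicity.

Write $W=W_{P_k}$. Sheaf cohomology on $Y$ lies in degrees $[0,n]$. Thus $\operatorname{Hom}(W,\mathcal L_N[i])$ agrees with $\operatorname{Hom}(W,\mathcal L[i])$ for $n\le i\le N$, and vanishes unless $0\le i\le N+n$. In each of the remaining $2n$ degrees its dimension is at most
$$\dim H^*\big(W^\vee\otimes(\mathcal H^0\mathcal L\oplus\mathcal H^1\mathcal L)\big),$$
which is independent of $N$. ∎

## 5. From sheaves to cycles

### 5.1 The uniform estimate

**Proposition 5.1.** *There is a constant $C_n$, depending only on $n$, with the following property. Let $[\omega]$ be integral and let $L$ be unobstructed. For each $I$ in a dense set of flat structures, there is $F\in D^b(Y)$ whose class $\alpha=[F]_Y$ is non-zero and satisfies*
$$\|\alpha\|\le C_n|\Omega_I(\alpha)|,\qquad\|\alpha\|\le C_n\operatorname{vol}(L).$$

*Proof.* Take $I=g^*I_0$, with $g$, $\Phi$ and $\kappa$ as in Section 3.2. Norms and volumes refer to $I$, except that $\|\cdot\|_0$ refers to $I_0$.

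*Step 1: test bundles.* Put $S_k=3k\cdot\mathrm{Id}$ and
$$Q_k=f_*(M^{-1}\otimes u^*G_k).$$
This bundle is semi-homogeneous, of rank $m^{2n}/\det D$ and slope $\mu_k=U^tS_kU-T$. Since $g\pi_{\mu_k}=\det(U)\pi_{S_k}$, we have
$$\|[Q_k]_Y\|=m^{2n}\|\pi_{\mu_k}\|=\kappa\det(D)\,\|\pi_{S_k}\|_0.\tag{5.1}$$

*Step 2: test tori.* The difference map $L\times P_{\mu_k}\to X$ has Jacobian at most $1$. By the area formula and Sard's theorem, some translate $P_k$ of $P_{\mu_k}$ is transverse to $L$ and satisfies
$$\#(P_k\cap L)\le\frac{\operatorname{vol}(P_k)\operatorname{vol}(L)}{\det D}.$$
Write $W_k=W_{P_k}$. By Lemma 2.3, $Q_k$ is an iterated extension of some number $\nu_k$ of twists of $W_k$ by elements of $\operatorname{Pic}^0(Y)$. By (2.1), $\|[Q_k]_Y\|=\nu_k\operatorname{vol}(P_k)$. Combining this with (5.1) gives
$$\nu_k\,\#(P_k\cap L)\le\kappa\,\|\pi_{S_k}\|_0\operatorname{vol}(L).\tag{5.2}$$

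*Step 3: mass.* Let $\mathcal L$ be given by Proposition 4.2 for these tori, and fix $N$. By upper semicontinuity, a general twist $W'$ of $W_k$ satisfies $\dim\operatorname{Hom}^*(W',\mathcal L_N)\le\dim\operatorname{Hom}^*(W_k,\mathcal L_N)$. Hence, for general $\eta\in\operatorname{Pic}^0(Y)$ and all $k$,
$$\dim\operatorname{Hom}^*(Q_k\otimes\eta,\mathcal L_N)\le\nu_k\dim\operatorname{Hom}^*(W_k,\mathcal L_N).$$
Choose $\xi\in\operatorname{Pic}^0(A)$ with $u^*\xi\cong f^*\eta$. By adjunction, the left side equals $\dim\operatorname{Hom}^*(G_k\otimes\xi,\Phi\mathcal L_N)$. Now Lemma 3.5(1), Lemma 4.3 and (5.2) give
$$\operatorname{mass}(\Phi\mathcal L_N)\le C_2\,\kappa N\operatorname{vol}(L)+O(1),\qquad C_2=C_1\sum_k\|\pi_{S_k}\|_0.$$
The constant $C_2$ depends only on $n$. The error term may depend on everything except $N$.

*Step 4: a small factor.* The complex $\Phi\mathcal L_N$ has at least $N/2$ non-zero cohomology sheaves. By Lemma 3.5(2) it has at least $N/(2n+2)$ HN factors. So for large $N$, one of these has mass at most $(2n+3)C_2\kappa\operatorname{vol}(L)$.

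By Lemma 3.3 this factor is $\Phi F$ for some $F\in D^b(Y)$. Put $\alpha=[F]_Y$. Lemma 3.3 and (3.1) give
$$|Z(\Phi F)|=\kappa|\Omega_I(\alpha)|,\qquad\|[\Phi F]_A\|_0=\kappa\|\alpha\|.$$
Thus $\alpha\ne0$, and Lemma 3.4 yields
$$\|\alpha\|\le C_0|\Omega_I(\alpha)|\le(2n+3)C_0C_2\operatorname{vol}(L).\qquad∎$$

Both inequalities are unchanged by rescaling $\omega$, so the proposition applies to rational forms as well.

### 5.2 Irrational forms

We now allow any linear symplectic form, and identify $H^2(X;\mathbb R)$ with the constant $2$-forms.

**Lemma 5.2.** *Let $L\subset(X,\omega)$ be unobstructed. For $\omega'\in R_L$ sufficiently close to $\omega$, there is an unobstructed Lagrangian $L'\subset(X,\omega')$. These may be chosen to converge smoothly to $L$ as $\omega'\to\omega$.*

*Proof.* For $\eta\in R_L$ choose a $1$-form $\beta_\eta$ on $X$, depending linearly on $\eta$, such that $d\beta_\eta|_L=\eta|_L$. Take $\eta=\omega'-\omega$. The form $\omega'-d\beta_\eta$ vanishes on $L$, and for small $\eta$ it tames the given $J$.

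Moser's argument gives a diffeomorphism $\psi$, tending to the identity as $\eta\to0$, with $\psi^*\omega'=\omega'-d\beta_\eta$. Then $L'=\psi(L)$ bounds no discs for the $\omega'$-tame structure $\psi_*J$. ∎

**Theorem 5.3** (= Theorem 1.5). *If $L$ is unobstructed and $I$ is a flat structure, there is a non-zero $\alpha\in H_n(X;\mathbb Z)$ annihilated by $R_L$, with $\|\alpha\|\le C_n|\Omega_I(\alpha)|$.*

*Proof.* We first choose approximations for which the denominators in Lemma 2.1 stay bounded. Fix an integral non-degenerate $\omega_0\in R_L$, and let $2^s$ be the exact power of $2$ dividing its Pfaffian. Consider the forms
$$\omega'=\omega_0+2^{s+1}\eta/c,\qquad\eta\in R_L\text{ integral},\quad c>0\text{ odd}.$$
They are dense in $R_L$. The integral form $c\omega'$ has Pfaffian congruent to $c^n\operatorname{Pf}(\omega_0)$ modulo $2^{s+1}$, so it has $\delta=2^s$.

Enumerate the proper rational subspaces of $R_L$. Choose forms $\omega_k\to\omega$ as above, with $\omega_k$ outside the first $k$ subspaces. Lemma 5.2 gives unobstructed Lagrangians $L_k\to L$ in $(X,\omega_k)$. Choose flat structures $I_k\to I$ for $\omega_k$ from the dense sets of Proposition 5.1.

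By that proposition and Lemma 2.1, there are non-zero classes
$$\alpha_k\in\frac1{2^sN_0}H_n(X;\mathbb Z)$$
such that
$$\omega_k\cap\alpha_k=0,\qquad\|\alpha_k\|_{I_k}\le C_n|\Omega_{I_k}(\alpha_k)|,\qquad\|\alpha_k\|_{I_k}\le C_n\operatorname{vol}_{I_k}(L_k).$$
These classes form a bounded subset of a fixed lattice. After passing to a subsequence, they all equal one class $\alpha$, and in the limit $\|\alpha\|\le C_n|\Omega_I(\alpha)|$.

The rational subspace $\{\eta\in R_L:\eta\cap\alpha=0\}$ contains infinitely many of the $\omega_k$, so it is all of $R_L$. Finally, replace $\alpha$ by $2^sN_0\alpha$. ∎

### 5.3 Conclusions

**Lemma 5.4.** *Let $0\ne\alpha\in\wedge^nV$. The contraction map $\wedge^2V^*\to\wedge^{n-2}V$ defined by $\alpha$ has rank at least $\binom n2$. If equality holds and $n\ge3$, then $\alpha$ is decomposable.*

*Proof.* Let $\mathcal R$ be the quotient of $\wedge^*V^*$ by the ideal of forms whose contraction with $\alpha$ vanishes. It satisfies Poincaré duality with top degree $n$, and the rank in question is $\dim\mathcal R_2$.

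Fix a monomial order. The monomials which are not initial terms of the ideal give a basis of $\mathcal R$, and they form a simplicial complex. This complex has a face with $n$ vertices, so it has at least $\binom n2$ edges.

If it has no other edges and $n\ge3$, then every face with $n-1$ vertices lies in that face. Hence $\dim\mathcal R_1=\dim\mathcal R_{n-1}=n$. This means that $\alpha$ lies in the top exterior power of an $n$-dimensional subspace. ∎

**Corollary 5.5** (= Theorem 1.2). *If $L$ is unobstructed, then $R_L$ has codimension at least $\binom n2$. If equality holds and $n\ge3$, then $R_L$ consists of the forms vanishing on a rational Lagrangian subspace.*

*Proof.* Apply Lemma 5.4 to the class $\alpha$ of Theorem 5.3. In the case of equality, $R_L$ is the whole kernel of contraction with $\alpha$, and $\alpha$ spans the top exterior power of a rational subspace $V'$. So $R_L$ consists of the forms vanishing on $V'$. As $\omega\in R_L$, the subspace $V'$ is Lagrangian. ∎

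**Corollary 5.6** (= Theorem 1.1). *If $X$ contains an unobstructed Lagrangian, then $d(\omega)\le n(3n-1)/2$. Equality occurs for every $n$.*

*Proof.* The smallest rational subspace of $H^2(X;\mathbb R)$ containing $[\omega]$ has dimension $d(\omega)$, and it is contained in $R_L$. Thus
$$d(\omega)\le\binom{2n}2-\binom n2=\frac{n(3n-1)}2.$$
For equality, take $\omega$ very general among the forms vanishing on a fixed rational $n$-plane. The corresponding linear torus is unobstructed. ∎

The extremal examples are the twisted torus fibrations discussed in [SS21, §1.2]. By Corollary 5.5, for $n\ge3$ there are no others.

**Corollary 5.7** (= Theorem 1.3). *Let $X=\mathbb C^n/\mathbb Z[i]^n$, and let $\omega$ be a very general real $(1,1)$-form of signature $(r,n-r)$, with $0<r<n$. Then $(X,\omega)$ has the three properties listed in Theorem 1.3.*

*Proof.* (1) The real $(1,1)$-forms make up a rational subspace, and by assumption it is the smallest one containing $\omega$. A rational class is therefore primitive exactly when it is annihilated by all $(1,1)$-forms. This means that it lies in $\wedge^{n,0}\oplus\wedge^{0,n}$, which is a rational subspace of dimension two.

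(3) Choose complex linear coordinates $w_j$ which diagonalize $\omega$, with the positive directions first. The coordinates $w_1,\dots,w_r,\bar w_{r+1},\dots,\bar w_n$ define a flat structure $I$. The form $\Omega_I$ has type $(r,n-r)$ for the original complex structure, so it vanishes on every rational primitive class. Theorem 5.3 now excludes unobstructed Lagrangians.

(2) Let $\alpha$ be integral and primitive. Let $\eta_1,\dots,\eta_s$ be a basis of the integral $(1,1)$-classes, and let $\widetilde X\to X$ be the principal torus bundle with these Chern classes. Its real cohomology is computed by
$$\wedge^*V^*\otimes\wedge^*(y_1,\dots,y_s),\qquad dy_j=\eta_j.$$
Consider the functional which sets the $y_j$ to zero and evaluates on $\alpha$. It vanishes on exact elements, since $\eta_j\cap\alpha=0$. Thus $\alpha$ lifts to $H_n(\widetilde X;\mathbb R)$, and hence to $H_n(\widetilde X;\mathbb Q)$.

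Framed bordism is rationally ordinary homology. A non-zero multiple of $\alpha$ is therefore represented by a map $h:L\to X$ which factors through $\widetilde X$, with $L$ closed and stably parallelizable. Then $h^*[\omega]=0$, and $TL\otimes\mathbb C$ is trivial because it is stably trivial of rank $\dim L$.

Choose an isomorphism $TL\otimes\mathbb C\cong h^*TX$ with null-homotopic determinant, where $TX$ carries the complex structure $I$. The Gromov–Lees $h$-principle [EM02] deforms $h$ to a graded Lagrangian immersion. When $n$ is odd, its double points can be removed by orientation-preserving Lagrange surgeries [Pt91], which do not change the homology class. ∎

## 6. Bounding cochains

This section is not needed for the preceding results, and its main statement is conditional.

Take $\Bbbk=\mathbb C$, so that $\Lambda$ is algebraically closed, and let $\Lambda_+$ denote the elements of positive valuation. Let $L$ be a closed oriented spin Lagrangian, possibly with transverse double points, carrying a complex local system of finite rank. Its Fukaya algebra [FOOO09, AJ10] is a curved $A_\infty$ structure $(\mathfrak m_k)$ on a finite-dimensional $\mathbb Z/2$-graded space $\mathsf H$. A *bounding cochain* is an odd element $b$, with coefficients in $\Lambda_+$, such that $\sum_k\mathfrak m_k(b,\dots,b)=0$.

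**Assumption 6.1.** Let $\Pi$ be $H_2(X,L;\mathbb Z)$ modulo torsion.

1. There is a closed cone in $\Pi\otimes\mathbb R$ on whose non-zero elements $\omega$ is positive, and there are operations $\mathfrak m_{k,\beta}$ indexed by its lattice points, with the following property. For every symplectic form $\omega'$ which vanishes on $L$ and is sufficiently close to $\omega$, the Fukaya algebra of $L\subset(X,\omega')$ is given by $\mathfrak m_k=\sum_\beta q^{\omega'(\beta)}\mathfrak m_{k,\beta}$.
2. For integral symplectic forms, Proposition 4.2 holds for every pair $(L,b)$ with non-zero Floer cohomology, with $\#(P_k\cap L)$ multiplied by the rank of the local system.

The first property is a version of Fukaya's trick [Fu10]. The second would follow as in Section 4 in a framework such as [AFOOO26], given a Künneth theorem and a comparison with the classical category of linear tori. We do not verify these properties here.

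The new issue is that a bounding cochain must survive the deformation of $\omega$. The following lemma, which is unconditional, deals with this.

**Lemma 6.2.** *Let $w\in\mathbb R_{>0}^s$ have rationally independent coordinates, and let $b\in\Lambda_+^r$. Let $\mathfrak p\subset\mathbb C[[t_1,\dots,t_s,x_1,\dots,x_r]]$ be the ideal of series vanishing at $(q^w,b)$. For every $w'$ sufficiently close to $w$, there is $b'\in\Lambda_+^r$ such that $\mathfrak p$ vanishes at $(q^{w'},b')$.*

*Proof.* We use induction on $r$. There is nothing to prove if $\mathfrak p=0$, which is always the case for $r=0$.

Otherwise choose $0\ne P\in\mathfrak p$, and let $t^a$ be the unique $t$-monomial of least $w$-weight occurring in it. The $t$-monomials occurring in $P$ generate a finitely generated ideal. By Perron's algorithm, there is a unimodular monomial substitution in $t$, with new variables of positive weight, after which $t^a$ divides all of them. It suffices to prove the lemma in the new variables.

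Dividing by $t^a$, we may thus assume that $P(0,x)\ne0$. After a linear change of the $x_j$, Weierstrass preparation shows that $\mathfrak p$ contains a distinguished polynomial in $x_r$. So $\mathbb C[[t,x]]/\mathfrak p$ is finite over the image of $\mathbb C[[t,x_1,\dots,x_{r-1}]]$.

By induction, this subring has an evaluation homomorphism to $\Lambda$ with $t=q^{w'}$. It extends to the whole ring because $\Lambda$ is algebraically closed. The image of $x_r$ is a root of the evaluated distinguished polynomial, so it lies in $\Lambda_+$. By Weierstrass division, the extension is evaluation at the resulting point. ∎

**Theorem 6.3.** *Suppose Assumption 6.1 holds. If $(L,b)$ has non-zero Floer cohomology, then for every flat structure $I$ there is a non-zero integral primitive class $\alpha$ with $\Omega_I(\alpha)\ne0$. In particular, every such pair has zero Floer cohomology in the tori of Theorem 1.1 and Corollary 5.7.*

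*Proof.* Let $\Pi_0\subset\Pi$ be the kernel of the area homomorphism. By Perron's algorithm, $\Pi/\Pi_0$ has a basis of classes of positive area whose non-negative span contains the image of the cone in Assumption 6.1(1). Their areas form a vector $w$ with rationally independent coordinates.

The Maurer–Cartan equation is now a system of equations in $\mathbb C[[t,x]]$, where $x$ denotes the coordinates of $b$. Given this equation, non-vanishing of Floer cohomology is equivalent to the vanishing of all minors of size $\lceil\frac12\dim\mathsf H\rceil$ of the Floer differential. These are equations of the same kind.

Choose rational vectors $w_k\to w$. They define classes in $H^2(X,L;\mathbb Q)$, which we represent by symplectic forms vanishing on $L$ and converging to $\omega$. By Lemma 6.2, for large $k$ there is a bounding cochain with non-zero Floer cohomology for the $k$th form. Moser's argument replaces these forms by rational constant forms $\omega_k\to\omega$, and $L$ by Lagrangians $L_k\to L$.

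The proof of Proposition 5.1 uses unobstructedness only through Proposition 4.2. By Assumption 6.1(2) it applies to $L_k$, with the volume bound multiplied by the rank of the local system. As in Theorem 5.3, we obtain a bounded sequence of non-zero $\omega_k$-primitive classes in a fixed lattice; here $\delta=1$. A constant subsequence gives $\alpha$.

For the last statement, the tori of Theorem 1.1 have no non-zero rational primitive class, by Lemma 5.4. For the tori of Corollary 5.7, use the flat structure from its proof. ∎
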